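\documentclass{amsart}
\usepackage{amssymb}
\newcommand\kk{\Bbbk}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\fm{\mathfrak{m}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cP{\mathcal{P}}
\newcommand\dl{^{\vee}}
\newcommand\tL{\widetilde L}
\newcommand\tA{\widetilde A}
\newcommand\bM{\overline M}
\newcommand\bCF{\overline{CF}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Four}{\mathbf{Four}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ev}{ev}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pp}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Exm}[Th]{Example}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\begin{document}

\title[Fourier transform along Lagrangian foliations]{Fukaya categories of tori and Fourier transform along Lagrangian foliations}
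\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define a Fourier transform for a symplectic torus with a linear Lagrangian foliation, whose leaves may be dense. It takes closed Lagrangian branes, not necessarily transversal to the leaves, to sheaves on a noncommutative mirror whose homogeneous coordinate ring consists of noncommutative theta functions. We prove that the transform is fully faithful over the Novikov field, and over the Novikov ring up to arbitrarily small torsion. This gives the embedding part of homological mirror symmetry for every linear symplectic torus of dimension at least four, including those which have no Lagrangian torus fibration.
\end{abstract}

\maketitle

\section*{Introduction}

Kontsevich's homological mirror conjecture \cite{Ko} predicts that the Fukaya category of a symplectic torus can be described by sheaves on a mirror space. D.~Arinkin and A.~Polishchuk \cite{AP} constructed the mirror functor as a Fourier transform along a Lagrangian torus fibration. Their Lagrangian submanifolds have to be transversal to the fibers, and they compare the transform with Floer theory only for the two-dimensional torus. They also asked for a version of the construction in which the fibration is replaced by a Lagrangian foliation.

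The case of fibrations has since been studied thoroughly. Linear Lagrangians and multisections were treated in \cite{F2} and \cite{KS}, and the standard four-torus in \cite{AS}. Then M.~Abouzaid \cite{Ab2,Ab3} embedded the Fukaya category of a smooth Lagrangian torus fibration, over a base with vanishing $\pi_2$, into the twisted derived category of its rigid analytic mirror.

However, most symplectic tori of dimension at least four contain no Lagrangian subtorus, and they can still have many objects in their Fukaya categories (Example \ref{ex}). On the other hand, every linear symplectic torus has linear Lagrangian foliations. K.~Fukaya \cite{F1} proposed to use them to produce a noncommutative mirror, with noncommutative theta functions as structure constants. For two-dimensional tori, this idea was developed in \cite{Ka} and \cite{PS}. In higher dimensions, a noncommutative mirror conjecture over $\mathbb C$ is formulated in \cite{ACHRW}, where the morphisms between affine Lagrangian subtori are computed. As far as we know, no mirror embedding was available for the closed Lagrangians of an arbitrary linear symplectic torus.

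In this paper we construct such an embedding over the Novikov ring (Theorem \ref{main}). The torus and the linear foliation are arbitrary. The Lagrangians are of the same kind as in \cite{Ab3}: graded, spin, and bounding no holomorphic discs for some almost complex structure. The theorem also recovers the torsion of Floer cohomology, which is lost over the Novikov field.

We test a closed Lagrangian against Lagrangian planes which become more and more nearly parallel to the leaves. The products in the Floer theory of these planes are given by a Gaussian formula. The main point is that the planes generate all closed Lagrangians, with an arbitrarily small loss of energy (Theorem \ref{gen}). To see this, take the barycentric subdivision of a fine triangulation of the torus, and draw through each vertex a plane whose slope records the type of the vertex. Each simplex bounds a family of small holomorphic polygons, and together these polygons sweep out the torus exactly once. Nothing in this picture depends on the arithmetic of the lattice.

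Several ingredients come from earlier work. We pass from the sweep to generation by the Cardy relation of \cite{Ab1}, with an extra input as in \cite{Ab2}. A filtered form of this generation criterion appears in \cite{ABC}. Our sheaves are a variant of those of D.~Tamarkin \cite{Ta} (see also \cite{IK}), and the idea of building such sheaves out of Floer complexes is used in \cite{Vi}. For integral symplectic forms, a different sheaf-theoretic embedding is given in \cite{KPS}. For the standard split torus, a sheaf model over the Novikov ring is proposed in \cite[Section 3.5]{HKKP}, where it is expected to contain the Fukaya category. Our theorem is a statement of this type, although we have not compared the definitions.

We do not prove the whole mirror conjecture. Our target is a large category, analogous to that of quasi-coherent sheaves, and we do not characterize the image of the transform. We also do not consider bounding cochains or convergence. In particular, the conjecture of \cite{ACHRW} over $\mathbb C$ is not settled here.

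\subsection{Organization}

The mirror is defined and the theorems are stated in Section 1. Section 2 is algebraic and treats the modules associated with planes. In Section 3 we set up Floer theory for planes together with closed Lagrangians. Section 4 proves that planes generate, and Section 5 deduces that the transform is fully faithful.

\subsection{Notation}

Fix a field $\kk$. Let $K$ be the group algebra with basis $T^\lambda$, $\lambda\in\R$. Let $R\supset\fm$ be the spans of the $T^\lambda$ with $\lambda\ge0$ and $\lambda>0$ respectively. The Novikov ring $\Lambda_0$ is the $T$-adic completion of $R$.

An $R$-module is \emph{almost zero} if it is killed by $\fm$. Since $\fm^2=\fm$, such modules are closed under extensions. The terms \emph{almost acyclic} and \emph{almost isomorphism} have the corresponding meaning. We use two elementary facts.

\smallskip
(N1) A complex $C$ is almost acyclic if and only if $\fm\otimes_RC$ is acyclic. In this case $C\simeq C\otimes^L_RR/\fm$, so $\RHom_R(C,\Lambda_0)$ is almost acyclic too.

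(N2) Let $F$ be a free $R$-module with completion $\widehat F$, and let $W$ be a product of copies of $\Lambda_0$. Then $\RHom_R(\widehat F,W)=\Hom_R(\widehat F,W)=\Hom_R(F,W)$. Indeed, $\widehat F/F$ is a $K$-module, and $\RHom_R(K,W)=0$ because $W$ is complete.
\smallskip

We follow \cite{Se} for gradings, orientations, transversality and gluing in Floer theory, but write the inputs of $\mu^d$ from left to right. The standard signs, for which see \cite{Se} and \cite{Ab1}, are suppressed. The one sign which we have to choose is introduced in Section \ref{cycle}.

\section{Main results}

\subsection{}

A linear symplectic torus with a linear Lagrangian foliation can be written as
$$X=V/\Gamma,\qquad V=\R^n_q\times\R^n_p,\qquad\omega=dp\wedge dq,$$
with leaves $q=\mathrm{const}$. Here $\Gamma\subset V$ is an arbitrary lattice. We assume that $n\ge2$, and give $V$ the standard complex coordinates $q-\sqrt{-1}\,p$.

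A \emph{plane} is a pair $\ell=(s,x)$ with $s\in\Z$ and $x\in X$. We call $s$ its \emph{slope}, and write $\ell<\ell'$ if $s<s'$. A \emph{lift} of $\ell$ is a pair $(s,v)$ with $v\in V$ over $x$. We think of it as the affine subspace $v+\{p=sq\}$, but we remember $v$, so that $\Gamma$ acts freely on lifts. This subspace is the graph of $dg$ for a quadratic function $g$ with Hessian $s\cdot\mathrm{id}$. We call $g$ a \emph{potential}; it is unique up to a constant. A \emph{corner} between two planes of different slopes is a pair of lifts, taken modulo $\Gamma$.

Fix a countable dense subset of $X$. Let $\cP$ be the set of planes $(s,x)$ with $s<0$ and $x$ in this subset. We define an $R$-linear category $A$ with the set of objects $\cP$. Put $A(\ell,\ell)=R$. For $\ell<\ell'$, let $A(\ell,\ell')$ be free with one generator $\theta$ for each corner. There are no other morphisms. For lifted planes $\ell_0<\ell_1<\ell_2$, the product is
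\begin{equation}\label{theta}
\theta(\ell_0,\ell_1)\,\theta(\ell_1,\ell_2)=T^{\frac{kl}{2(k+l)}|q_{01}-q_{12}|^2}\,\theta(\ell_0,\ell_2).
\end{equation}
Here $k=s_1-s_0$, $l=s_2-s_1$, and $q_{ij}$ is the $q$-coordinate of $\ell_i\cap\ell_j$. This is the Gaussian which occurs in the classical product formula for theta functions. We call $A$ the \emph{ring of noncommutative theta functions}. An \emph{$A$-module} is a contravariant $R$-linear functor from $A$ to $R$-modules.

\subsection{}

The space with homogeneous coordinate ring $A$ has the following description, which depends only on $X$ and the foliation. Let $Y=\R^n_q\times\R_t$. Its nonempty open sets are, by definition, the sets
$$U_h=\{t<h(q)\},$$
where $h:\R^n\to(-\infty,+\infty]$ is lower semicontinuous and bounded below by a quadratic function. Let $\widetilde\Gamma$ be the discrete group of transformations
$$(q,t)\mapsto(q+\alpha,\;t+\beta\cdot q+c),\qquad(\alpha,\beta)\in\Gamma,\quad c\in\R.$$
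A \emph{sheaf on the mirror} $X\dl$ is a $\widetilde\Gamma$-equivariant sheaf of $\kk$-vector spaces on $Y$. We denote the category of such sheaves by $\Sh(X\dl)$ and its derived category by $D(X\dl)$. They are $R$-linear: $T^c$ acts as the restriction $F(U_h)\to F(U_{h-c})\simeq F(U_h)$.

A sheaf $F$ defines an $A$-module $\rho F$. Its value at $\ell$ is $F(U_g)$, where $g$ is any potential of any lift of $\ell$. The element $\theta(\ell,\ell')$ acts by restriction along $U_g\subset U_{g'}$, with potentials normalized by $\min(g'-g)=0$. The following is an analogue of Serre's description of sheaves on a projective variety.

\begin{Pp}\label{serre}
The functor $\rho$ has an exact left adjoint $S\mapsto S^\sharp$, and $(\rho F)^\sharp=F$. Thus $\Sh(X\dl)$ is the quotient of the category of $A$-modules by the modules with $S^\sharp=0$.
\end{Pp}

\subsection{}

A \emph{brane} is a closed embedded Lagrangian $L\subset X$ with a grading, a spin structure, and a tame almost complex structure $J_L$ for which $L$ bounds no nonconstant holomorphic discs. Let $\tL\subset V$ be its full preimage. A finite sequence of branes is \emph{in general position} if the following conditions hold.

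\smallskip
(G1) Each $\tL$ meets every lifted plane in a totally disconnected set.

(G2) The branes are transversal to each other and to the planes of $\cP$. Three of these lifted Lagrangians, no two of which are parallel planes, have no common point unless all three are planes.
\smallskip

These conditions hold after a generic Hamiltonian perturbation (Lemma \ref{generic}). The sequences in general position form the Fukaya pre-category of $X$ in the sense of \cite{KS}. It is defined over $\Lambda_0$, and so are the Floer cohomology groups $HF^*(L,L')$ below.

In Section 3 we show that the Floer complexes $CF(\ell,L)$, $\ell\in\cP$, form an $A_\infty$-module $M_L$ over $A$. By means of the bar resolution, we view $M_L$ as an object of the derived category of $A$-modules. The \emph{Fourier transform} of $L$ is
$$\Four(L)=M_L^\sharp\in D(X\dl).$$
The operations $\mu^d$ define $\Four$ on morphisms, compatibly with products.

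\begin{Th}\label{main}
For any two branes $L,L'$ in general position and any $i$, the map
$$HF^i(L,L')\to\Hom_{D(X\dl)}(\Four(L),\Four(L')[i])$$
is an almost isomorphism. In particular, $\Four$ becomes fully faithful when $T$ is inverted.
\end{Th}

\begin{Exm}\label{ex}
Let $X$ be an abelian surface of Picard rank one with holomorphic $2$-form $\Omega$. Put $\omega=\operatorname{Re}(\zeta\Omega)$ for a very general $\zeta\in\mathbb C^*$. An integral class killed by $\omega$ is then killed by $\Omega$, so it is a multiple of the polarization and is not isotropic unless it is zero. Hence $X$ has no smooth Lagrangian torus fibration, and $\omega$ is not a multiple of a rational form. Nevertheless, every smooth complex curve in $X$ is special Lagrangian. It bounds no holomorphic discs for a generic almost complex structure, since such discs have virtual dimension $-1$ (cf.\ \cite{AS}). So Theorem \ref{main} applies to all these curves.
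\end{Exm}

\begin{Rem}
Suppose that the foliation is a fibration and that $L$ is transversal to the fibers. Then $\tL$ is a union of graphs, each of which meets a sufficiently steep plane $\ell$ once. So $M_L(\ell)$ consists of the functions on the set of sheets of $\tL$ which tend to zero $T$-adically. These are the counterparts of the rapidly decreasing sections in \cite{AP}. The elements $(0,\beta)\in\Gamma$ play the role of the monomials on the mirror torus.
\end{Rem}

\subsection{}

For a finite set $\cA$ of planes, consider the bar complex
$$B_\cA(L,L')=\bigoplus_{a_0<\dots<a_k\text{ in }\cA}CF(L,a_0)\,\widehat\otimes\,CF(a_0,a_1)\,\widehat\otimes\cdots\widehat\otimes\,CF(a_k,L')[k].$$
The operations $\mu^{k+2}$ define a chain map $\mu:B_\cA(L,L')\to CF(L,L')$. The geometric part of the proof of Theorem \ref{main} is the following statement.

\begin{Th}\label{gen}
Let $L,L'$ be in general position, and let $\varepsilon>0$ and $s>0$, $s\in\Z$. There exist a finite set $\cA$ of planes with slopes $s,s+1,\dots,s+2n$ and a chain map
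$$\kappa:CF(L,L')\to B_\cA(L,L')$$
such that $\mu\circ\kappa$ is homotopic to $T^\varepsilon\cdot\mathrm{id}$. Given finitely many other branes and planes satisfying {\rm(G2)} together with $L,L'$ and $\cP$, one can choose $\cA$ so that {\rm(G2)} remains true when $\cA$ is added.
\end{Th}

\section{Theta functions and sheaves}

\subsection{Proof of Proposition \ref{serre}}

Let $\Pi$ be the set of lifts of planes of $\cP$ equipped with a potential. We denote its elements by their potentials. Put $g\preceq g'$ if $g\le g'$ everywhere and either the lifted planes coincide or the first has a smaller slope. The group $\widetilde\Gamma$ acts freely on $\Pi$. The exponent in \eqref{theta} equals
\begin{equation}\label{area}
\min(g_2-g_0)-\min(g_1-g_0)-\min(g_2-g_1).
\end{equation}
It follows that an $A$-module is the same as a $\widetilde\Gamma$-equivariant presheaf on $\Pi$. The arrow $g\preceq g'$ corresponds to $T^{\min(g'-g)}\theta$, where $\theta=1$ if the planes coincide.

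For $y=(q_0,t_0)\in Y$, put $\Pi_y=\{g\in\Pi:y\in U_g\}$. Suppose that $t_0<t_1<h(q_0)$. For $s\ll0$, the function $t_1+\frac s2|q-q_1|^2$ lies below $h$ for all $q_1$ near $q_0$. By density, we can choose $q_1$ so that it belongs to $\Pi_y$. Hence $\Pi_y$ is directed downwards, and the $U_g$ with $g\in\Pi_y$ form a base of neighborhoods of $y$.

The left adjoint of $\rho$ takes $S$ to the tensor product over $\Pi$ of $S$ with the diagram of sheaves $g\mapsto\kk_{U_g}$. Here and below, $\kk_U$ is the constant sheaf on $U$ extended by zero. The stalks are
\begin{equation}\label{stalk}
S^\sharp_y=\varinjlim_{g\in\Pi_y}S(g).
\end{equation}
Both assertions follow from this formula. \qed

\medskip
By exactness, $\sharp$ is also left adjoint to the derived functor $\mathbf R\rho$, and $(\mathbf R\rho F)^\sharp=F$.

\subsection{Modules associated with planes}

For planes $\ell<\ell'$, let $CF(\ell,\ell')$ be the completed direct sum of the modules $\Lambda_0\theta$ over all corners, and let $\bCF(\ell,\ell')$ be their direct product. A plane $a$ of positive slope defines, by formula \eqref{theta}, two $A$-modules
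$$M_a=CF(-,a)\subset\bM_a=\bCF(-,a).$$

\begin{Lm}\label{planes}
Let $a'$ be a plane of positive slope.

$(i)$ If $S$ is a complex of $A$-modules and $S^\sharp$ is acyclic, then $\RHom_A(S,\bM_{a'})$ is almost acyclic.

$(ii)$ If $a<a'$ is another plane of positive slope, then the multiplication map $\bCF(a,a')\to\RHom_A(M_a,\bM_{a'})$ has an almost acyclic cone.
\end{Lm}

\begin{proof}
Let $\tA$ be the category defined like $A$, but with the lifts of the planes of $\cP$ as objects. We view $A$-modules as $\Gamma$-equivariant $\tA$-modules. Choose a potential $g_\ell$ for every lifted plane. By \eqref{area}, the identification
$$\theta(\ell,\ell')=T^{\max(g_\ell-g_{\ell'})}\in K$$
turns \eqref{theta} into the multiplication of $K$.

Fix a lift of $a'$, and denote its potential by $f$. For a lifted plane $\ell<a'$, put
$$E(\ell)=R\cdot T^{\min(f-g_\ell)}\subset K.$$
This is a covariant functor of $\ell$, and $\Hom_R(E(\ell),\Lambda_0)=\Lambda_0\theta(\ell,a')$. The module $\bM_{a'}$ is the product of the $\Gamma$-translates of this last module. Therefore
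\begin{equation}\label{dual}
\RHom_A(S,\bM_{a'})=\RHom_R(S\otimes^L_{\tA}E,\Lambda_0).
\end{equation}

Now we localize $E$ over $\R^n$, taken with its usual topology. The set $O(\ell,\lambda)=\{f-g_\ell<\lambda\}$ is an open ball if $\lambda>\min(f-g_\ell)$, and is empty otherwise. Put
$$\cE(\ell)=\bigoplus_{\lambda\in\R}\kk_{O(\ell,\lambda)}T^\lambda.$$
If $\nu\ge\max(g_\ell-g_{\ell'})$, then $O(\ell,\lambda)\subset O(\ell',\lambda+\nu)$. So $\cE$ is a covariant functor to sheaves of $R$-modules, and
$$\mathbf R\Gamma_c(\cE(\ell))[n]=\fm\otimes_RE(\ell).$$
Since $\mathbf R\Gamma_c$ commutes with direct sums, we get
\begin{equation}\label{local}
\fm\otimes_R(S\otimes^L_{\tA}E)=\mathbf R\Gamma_c(S\otimes^L_{\tA}\cE)[n].
\end{equation}

Let $q\in\R^n$ and $y=(q,f(q))$. On $\tA$, the stalk $\cE_q$ is the directed union of the representable functors $T^\lambda\tA(\ell,-)$ with $g_\ell+\lambda\in\Pi_y$. Hence it is flat, and \eqref{stalk} gives $S\otimes^L_{\tA}\cE_q=S^\sharp_y$. Now $(i)$ follows from \eqref{dual}, \eqref{local} and (N1).

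In $(ii)$, we may replace $M_a$ by the uncompleted direct sum, by (N2). Over $\tA$, this is the sum of the modules $S_{\tilde a}=R\,\theta(-,\tilde a)$ over all lifts $\tilde a$ of $a$. We claim that the multiplication
$$S_{\tilde a}\otimes^L_{\tA}\cE\to\cE(\tilde a)$$
is an isomorphism. At $q$, the left side is the union of the submodules $T^\lambda R\,\theta(\ell,\tilde a)\subset K$ with $g_\ell+\lambda\in\Pi_y$. It contains $T^\nu$ exactly when some $g\in\Pi_y$ satisfies $g\le g_{\tilde a}+\nu$. By the previous subsection, this means that $f(q)<g_{\tilde a}(q)+\nu$, that is, $q\in O(\tilde a,\nu)$. This proves the claim.

By \eqref{local}, the map $S_{\tilde a}\otimes^L_{\tA}E\to E(\tilde a)$ has an almost acyclic cone. It remains to sum over $\tilde a$ and apply $\RHom_R(-,\Lambda_0)$.
\end{proof}

\section{Floer theory with planes}

\subsection{General position}

\begin{Lm}\label{generic}
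Conditions {\rm(G1)} and {\rm(G2)} hold after a generic Hamiltonian perturbation of the branes.
\end{Lm}

\begin{proof}
Condition (G2) consists of countably many transversality conditions. If (G1) fails, then some lifted plane is non-transversal to $\tL$ at infinitely many points of a small ball. The $(n+1)$-tuples of distinct points of $\tL$ in this ball depend on $n(n+1)$ parameters. To lie on one plane of a given slope imposes $n^2$ conditions, and non-transversality imposes $n+1$ more. Hamiltonian perturbations move the positions and the tangent spaces at distinct points independently. So generically there are no such tuples. It is enough to consider countably many balls and slopes.
\end{proof}

\subsection{Compactness}

We count holomorphic curves in $V$ modulo $\Gamma$. Their boundary components are labelled by lifted planes and by preimages of branes. A \emph{corner} is now any pair of labels together with an intersection point, modulo $\Gamma$. Distinct planes on one curve will always have distinct slopes.

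We use no Hamiltonian terms. The almost complex structures are tame, $\Gamma$-invariant and domain-dependent, and they are chosen consistently with degenerations of the domains. They are equal to $J_L$ along a side labelled by $\tL$. They are standard on domains all of whose labels are planes, and otherwise generic. By (G2), a curve with at least three labels, one of them a brane, is nonconstant. So such curves are regular, and so are strips. There are no sphere bubbles. There are no disc bubbles with a single label, either on $\tL$ (by the choice of $J_L$) or on a plane (by exactness). The only new issue is that curves might escape to infinity.

\begin{Lm}\label{diam}
The diameter of a connected holomorphic curve is bounded in terms of its area and the planes and branes labelling it. The bound does not depend on the lifts of the planes.
\end{Lm}

\begin{proof}
Let $Z_r\subset V$ be the set of points at distance less than $r$ from two different labels. We claim that, for small $r$ and all choices of lifts, $Z_r$ contains no path of diameter $1$. Otherwise, take such paths with $r\to0$, translate them by $\Gamma$ into a compact set, and pass to a limit of the paths and of the planes near them. We obtain a continuum of diameter $1$ contained in the union of the pairwise intersections of the limiting labels. By (G1) and (G2), this is a finite union of closed totally disconnected subsets of $V$. Such a union is totally disconnected, a contradiction.

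Fix such an $r$. A ball of radius $r$ centered outside $Z_r$ meets at most one label, and each label has bounded geometry. Suppose that our curve passes through the center and leaves the ball. By the monotonicity lemma \cite[Section 4]{Si}, it has area at least $\delta_0>0$ in the ball. The proof of that lemma uses only the isoperimetric inequality and the estimate $|du|^2\le C\,u^*\omega$, so it applies to our compact families of domain-dependent structures.

Finally, take concentric spherical shells of width $1$, separated by gaps of width $2r$. In each shell which it crosses, the curve has a point outside $Z_r$. The corresponding balls are disjoint, so the area bounds the number of shells crossed.
\end{proof}

Thus Gromov compactness applies as usual. Moreover, for given planes, branes and area bound, \emph{there are only finitely many rigid polygons with all corners but one prescribed}. Indeed, lift one prescribed corner. By Lemma \ref{diam}, each of the others has finitely many possible lifts. These determine all the labels, and leave finitely many possibilities for the last corner.

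For any two objects, planes or branes, let $CF$ be the completed direct sum of copies of $\Lambda_0$ indexed by the corners, and let $\bCF$ be the direct product. For two branes they coincide. We define $\mu^d$ by counting rigid polygons with weights $\pm T^{\mathrm{area}}$. By the finiteness just proved, $\mu^d$ is defined on $CF$. It is also defined, with values in $\bCF$, when one of the inputs lies in $\bCF$. The $A_\infty$-relations hold in both cases.

We only use \emph{directed} categories: their objects are ordered, slopes of planes increase, and strict units are adjoined. A brane $L$ gives two $A_\infty$-modules
$$M_L=CF(-,L)\subset\bM_L=\bCF(-,L)$$
over the planes of $\cP$. They are concentrated in a finite range of degrees, because the phases of $L$ and of the planes are bounded. The same range can be used for all $C^1$-small perturbations of $L$.

\subsection{Polygons bounded by planes}

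We grade a plane of slope $s$ by the phase $-\frac n\pi\arctan s$. For $\ell<\ell'$, a corner has degree $0$ as a morphism from $\ell$ to $\ell'$, and degree $n$ in the opposite direction.

\begin{Lm}\label{linear}
Let $\ell_0<\dots<\ell_d$ be lifted planes with potentials $g_i$, $d\ge1$. On each disc with $d+1$ boundary punctures, there is exactly one holomorphic polygon with sides labelled $\ell_0,\dots,\ell_d$ counterclockwise. It is regular, and its area is
$$\min(g_d-g_0)-\sum_{i=1}^d\min(g_i-g_{i-1}).$$
\end{Lm}

\begin{proof}
The area is found by integrating $p\,dq$ along the boundary. The boundary problem is affine, and its linear part is the same problem for the parallel planes through the origin. The linear part has index $0$ by the computation of degrees. It is injective, because all its solutions have area zero. Hence it is bijective.
\end{proof}

So, for planes, $\mu^d=0$ unless $d=2$, for degree reasons, and $\mu^2$ is given by \eqref{theta} up to sign. Since all these problems are regular, the sign is unchanged when a plane is translated. It is therefore a $2$-cocycle on the ordered set of slopes. Such a cocycle is a coboundary, and we remove it by changing the signs of the generators. Thus $M_L$ and $\bM_L$ are $A_\infty$-modules over $A$.

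\begin{Lm}\label{same}
The map $M_L^\sharp\to\bM_L^\sharp$ is an isomorphism in $D(X\dl)$.
\end{Lm}

\begin{proof}
A polygon of bounded area with a prescribed input $\theta$ stays at a bounded distance from this corner. So every operation with such an input takes $\bM_L$ to $M_L$. Hence all the $\theta$ act by zero on the cohomology of $\bM_L/M_L$, and the stalks \eqref{stalk} of this cohomology vanish.
\end{proof}

\subsection{Hamiltonian diffeomorphisms}

\begin{Lm}\label{cont}
Consider a directed category formed by $\cP$ and finitely many other planes and branes, all in general position. Let $L$ be one of the branes, and let $\delta>0$. One can insert, immediately after $L$, an arbitrarily $C^\infty$-small Hamiltonian perturbation $L^+$ of $L$, and find a cocycle $c\in CF^0(L,L^+)$, with the following property. For all objects $P$ before $L$ and all branes $P'$ after $L^+$, the cones of the multiplications by $c$
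$$CF(P,L)\to CF(P,L^+),\qquad\bCF(P,L)\to\bCF(P,L^+),$$
$$CF(L^+,P')\to CF(L,P')$$
have cohomology killed by $T^\delta$.
\end{Lm}

\begin{proof}
This is the usual Hofer estimate for continuation maps (cf.\ \cite{Ch}). Take a generic small Hamiltonian with $\int_0^1\max|H_t|\,dt\le\delta/4$, and move both $L$ and $J_L$ by its flow. Count curves with this moving boundary condition, correcting the area by the boundary integral of $H$ so that it is a homotopy invariant. The correction is at most $\delta/4$.

After multiplication by $T^{\delta/4}$, the counts of strips give chain maps over $\Lambda_0$ in both directions, and both of their compositions are homotopic to $T^{\delta/2}$. The similar count of discs with one output gives $c$. By gluing, multiplication by $c$ is homotopic to the continuation map. Its kernel and cokernel on cohomology are thus killed by $T^{\delta/2}$.

It remains to check that Lemma \ref{diam} persists. In all these moduli spaces, the boundary condition moves only within at most two half-discs of bounded size in the domain. There is no bubbling, so the derivative is bounded on these half-discs, and their images have bounded diameter. Hence they affect only a bounded number of the shells in the proof of Lemma \ref{diam}.
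\end{proof}

\section{Planes generate the Fukaya category}

In this section we prove Theorem \ref{gen}.

\subsection{The cycle of a triangulation}\label{cycle}

Take the barycentric subdivision of a fine $\Gamma$-invariant linear triangulation of $V$. If a vertex $v$ is the barycenter of an $i$-dimensional simplex, put $a_v=(s+i,v)$. Let $\cA$ be the finite set of planes so obtained.

The vertices of a simplex $\tau$ of the subdivision give lifted planes $a_0<\dots<a_k$. If $k\ge1$, we associate with $\tau$ the cyclic word of corners
$$w_\tau=(\theta_{01},\theta_{12},\dots,\theta_{k-1,k},\eta).$$
Here $\theta_{i,i+1}=\theta(a_i,a_{i+1})$, and $\eta$ is the corner of degree $n$ from $a_k$ to $a_0$. The polygons with inputs $w_\tau$ and no output are those of Lemma \ref{linear}. Denote their area by $e_\tau$. It is a translation-invariant quadratic form in the vertices of $\tau$. So we can take the triangulation so fine that $e_\tau\le\varepsilon$ for all $\tau$.

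For a simplex $\sigma$ of dimension $2n$, let $\sgn\sigma=\pm1$ compare the orientation given by the order of its vertices with that of $V$. All counts below are summed over such $\sigma$ modulo $\Gamma$, with the coefficients
\begin{equation}\label{coef}
\sgn\sigma\cdot T^{\varepsilon-e_\sigma}\in R.
\end{equation}

The resulting combination of the words $w_\sigma$ is a Hochschild cycle, in the following concrete sense. Multiplying two cyclically adjacent letters of $w_\sigma$ removes one plane. By Lemma \ref{linear}, there is exactly one triangle for this product, and the result is $\pm T^{e_\sigma-e_\tau}w_\tau$, where $\tau$ is the corresponding facet. The sign depends only on the slope of the removed plane. Now $\tau$ lies in exactly two simplices $\sigma$ and $\sigma'$. Their extra vertices have the same slope and lie on opposite sides of $\tau$, so $\sgn\sigma=-\sgn\sigma'$. Hence \emph{the two contributions to $w_\tau$ cancel}.

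\subsection{Sweeping out the torus}

Let $\dim\tau=k\ge1$. An interior point of $\tau$, with barycentric coordinates $(t_0,\dots,t_k)$, defines a division of the unit circle into consecutive arcs of lengths $2\pi t_i$. This identifies the interior of $\tau$ with the moduli space of discs having sides $a_0,\dots,a_k$ and the interior marked point $0$. Let $u$ be the unique polygon on this disc, and put $\ev(t_0,\dots,t_k)=u(0)$. We obtain a $\Gamma$-equivariant map
$$\ev:V\setminus\{\text{vertices}\}\to V,$$
which is smooth on each open simplex.

\begin{Lm}\label{degree}
Almost every $x\in V$ lies on none of the planes $a_v$ and has finitely many preimages under $\ev$. They are regular points in open $2n$-simplices, and their number, counted with the orientation of $V$, is $1$.
\end{Lm}

\begin{proof}
Let a point of $\tau$ converge to an interior point of a face $\tau'$. Consider the component of the Gromov limit which carries the marked point. Its sides are labelled by the vertices of $\tau'$. If $\dim\tau'\ge1$, this component is the unique polygon of Lemma \ref{linear}. So $\ev$ is continuous. If $\tau'$ is a vertex $v$, the component is a disc with boundary on $a_v$, and hence is constant. By Lemma \ref{diam}, the limit values of $\ev$ at $v$ thus lie in a closed ball $D_v\subset a_v$ centered at $v$.

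By Sard's theorem, almost every $x$ avoids the planes $a_v$ and the images of the lower simplices, and is a regular value on the open $2n$-simplices. Fix such an $x$. In a small ball around each vertex $v$, replace $\ev$ by the linear cone with apex $v$ over its boundary values. Both the old and the new values in this ball are close to the convex set $D_v$. So the preimage of $x+\Gamma$ does not change. The new map is continuous and equivariant. It therefore descends to a map $X\to X$ homotopic to the identity, which has degree $1$.
\end{proof}

Translating the triangulation translates the planes $a_v$ and the values of $\ev$. After a generic translation, Lemma \ref{degree} applies to all points of $\tL\cap\tL'$, and the last assertion of Theorem \ref{gen} holds.

\subsection{Proof of Theorem \ref{gen}}

For a $2n$-simplex $\sigma$, we use two families of domains. They are the families of discs with two outputs and of annuli from \cite{Ab1}, with one extra input whose position is determined by the other punctures.

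\emph{Strips.} Let $0\le i\le j\le2n$. On one boundary line of $\R\times[0,1]$, put an input $z\in CF(L,L')$ at the coordinate $0$. On the other line, put the inputs
$$\theta_{j,j+1},\dots,\theta_{2n-1,2n},\eta,\theta_{01},\dots,\theta_{i-1,i}.$$
Here $\eta$ is at the coordinate $0$, and the other inputs move freely. The ends of the strip are outputs $x\in CF(L,a_i)$ and $y\in CF(a_j,L')$. A rigid curve $u$ contributes
$$\pm T^{\operatorname{area}u}\;x\otimes\theta_{i,i+1}\otimes\dots\otimes\theta_{j-1,j}\otimes y.$$
Summing with the coefficients \eqref{coef}, we get $\kappa(z)\in B_\cA(L,L')$.

\emph{Annuli.} Take the annuli $1\le|\zeta|\le r$, where $1<r<\infty$. The outer circle has an input $z$ at $-r$ and an output $z'$ at $r$, and its sides are labelled by $L$ and $L'$. The inner circle carries the inputs $w_\sigma$. Here $\eta$ is at $-1$, and the other inputs move freely. The moduli space has dimension $\deg z'-\deg z+1$. The count of rigid curves, with the coefficients \eqref{coef}, defines an operator $h$ of degree $-1$ on $CF(L,L')$.

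We also consider these families for all the faces of $\sigma$, and choose the almost complex structures by induction on the dimension of the face. So the choices for two adjacent simplices agree on their common facet. By Lemma \ref{diam}, curves of bounded area stay at a bounded distance from $\sigma$. Hence the sums defining $\kappa$ and $h$ converge.

Consider moduli spaces of dimension at most $1$ in either family. We first examine collisions of $m$ inputs on the planes, away from the end $r=\infty$. All components other than polygons bounded by planes are regular, so those of negative virtual dimension do not exist.

\emph{Case 1:} $m=2$. The bubble is the unique triangle, and the remaining curve belongs to the family for a facet of $\sigma$. These are boundary points of the one-dimensional spaces.

\emph{Case 2:} $3\le m\le2n$. By Lemma \ref{linear}, the bubble moves in a family of dimension $m-2>0$. So the remaining curve has negative virtual dimension, and this case does not occur.

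\emph{Case 3:} $m=2n+1$. The bubble is attached at a node lying on a single plane. With this node marked, it moves in a family of dimension $2n-1$, and the node imposes $n$ conditions. The stratum has virtual dimension at most $0$. So the remaining curve has virtual dimension at most $1-n<0$, and this case does not occur either.

Now we list the boundary of the one-dimensional spaces of strips. Breaking at the input $z$ gives $\kappa(\mu^1z)$. Breaking at the two ends gives the terms of the bar differential of $\kappa(z)$ which involve the first or the last factor. The other terms of the bar differential remove a plane $a_k$ with $i<k<j$, while Case 1 removes a plane $a_k$ with $k<i$ or $k>j$. In both situations, the contributions of the two simplices adjacent to the resulting facet cancel, by Section \ref{cycle}. Hence $\kappa$ is a chain map.

Finally, we list the boundary of the one-dimensional spaces of annuli. Breaking at $z$ or $z'$ gives $h\mu^1$ and $\mu^1h$. The contributions of Case 1 cancel as before. As $r\to1$, the annulus breaks along two arcs into a strip of the first family and a polygon with sides $L,a_i,\dots,a_j,L'$. This gives $\mu\kappa(z)$.

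As $r\to\infty$, the annulus breaks into two discs joined at an interior node. The outer disc is a strip from $z$ to $z'$ with a marked point, and on it we take the almost complex structure which defines the differential of $CF(L,L')$. Since $\deg z'\le\deg z$ in moduli spaces of dimension at most $1$, this strip is constant and $z'=z$. The inner disc is then a polygon whose marked point maps to $z$. By Lemma \ref{degree}, it has no further degenerations, and the configuration is regular. It has area $e_\sigma$. Its orientation is that of the parameter simplex given by the order of the vertices, up to a sign which is independent of $\sigma$, because the boundary problems for different $\sigma$ differ by translations of the planes. So, by \eqref{coef} and Lemma \ref{degree}, this end contributes $\pm T^\varepsilon z$.

Thus $\mu\kappa$ is homotopic to $\pm T^\varepsilon\cdot\mathrm{id}$. It remains to change the sign of $\kappa$ if necessary. \qed

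\section{The Fourier transform is fully faithful}

\subsection{From planes to branes}

\begin{Lm}\label{vanish}
Let $\cA$ be as in Theorem \ref{gen} for a pair $L,L^+$ and a number $\varepsilon$. Let $N$ be a covariant or contravariant $A_\infty$-module over the directed category $L<\cA<L^+$, whose values are $T$-adically complete and have no $T$-torsion. Suppose that $N(a)$ is almost acyclic for all $a\in\cA$. Then, for any cocycle $c\in CF(L,L^+)$, the element $T^{2\varepsilon}c$ acts by zero on the cohomology of $N$.
\end{Lm}

\begin{proof}
The two cases are symmetric, so let $N$ be covariant. Consider the bar complex
$$W=\bigoplus_{a_0<\dots<a_k}N(a_0)\,\widehat\otimes\,CF(a_0,a_1)\,\widehat\otimes\cdots\widehat\otimes\,CF(a_k,L^+)[k].$$
Write $\kappa(c)=\sum y_0\otimes\dots\otimes y_{k+1}$. Since $\kappa(c)$ is closed, the formula
$$\xi\mapsto\sum\ \sum_{i=0}^k\pm\mu(\xi,y_0,\dots,y_i)\otimes y_{i+1}\otimes\dots\otimes y_{k+1}$$
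defines a chain map $N(L)\to W$. Compose it with the multiplication $W\to N(L^+)$. By the $A_\infty$-relation, the map $\xi\mapsto\sum\pm\mu(\xi,y_0,\dots,y_{k+1})$ is a homotopy between this composition and the action of $\mu\kappa(c)$. So, on cohomology, the action of $T^\varepsilon c$ factors through $H^*(W)$.

It remains to show that $W$ is almost acyclic. Filter it by $k$ and by the degree of the last factor. The filtration is finite, and its quotients are completed direct sums of shifts of the complexes $N(a)$. A cocycle in such a sum has components $T^{\lambda_\alpha}\xi_\alpha$ with $\lambda_\alpha\to\infty$. The $\xi_\alpha$ are cocycles, since there is no $T$-torsion. For any $\nu>0$ we can write $T^\nu\xi_\alpha=d\xi'_\alpha$, and the series $\sum T^{\lambda_\alpha}\xi'_\alpha$ converges. Hence $T^\nu$ times our cocycle is a coboundary.
\end{proof}

We apply this lemma in the following way. Suppose that a construction $N$ is defined on $L$, and also on the objects $L^+$ and $\cA$ supplied by Lemma \ref{cont} and Theorem \ref{gen} for every $\delta$ and $\varepsilon$. Suppose that

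\smallskip
(a) $N$ satisfies the hypotheses of Lemma \ref{vanish};

(b) the cone of the action of the element $c$ of Lemma \ref{cont} on $N$ has cohomology killed by $T^{C\delta}$, where $C$ does not depend on $\delta$.
\smallskip

\noindent Then $H^*N(L)$ is killed by $T^{2\varepsilon+C\delta}$ for all $\varepsilon,\delta>0$. So \emph{$N(L)$ is almost acyclic}.

Condition (b) will follow from a simple observation. The cones of $M_L\to M_{L^+}$ and $\bM_L\to\bM_{L^+}$ have cohomology in at most $w$ degrees, where $w$ does not depend on $\delta$. This cohomology is killed by $T^\delta$. By induction on truncations,
\begin{equation}\label{kill}
T^{w\delta}\text{ is zero on both cones in the derived category of $A$-modules.}
\end{equation}

\subsection{Proof of Theorem \ref{main}}

Write $\hom_A$ for the complex of morphisms of $A_\infty$-modules. Let $P<P'$ be two objects placed after $\cP$, each of which is a brane or a plane of positive slope. By (N2), the complex $\hom_A(M_P,\bM_{P'})$ computes $\RHom_A(M_P,\bM_{P'})$. The operations $\mu^d$ define the Yoneda map, and we put
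$$N(P,P')=\Cone\big(\bCF(P,P')\to\hom_A(M_P,\bM_{P'})\big).$$
This complex is complete and has no $T$-torsion. The Yoneda map is a morphism of $A_\infty$-bimodules, with higher components again given by the $\mu^d$. So $N$ is a contravariant module in $P$ and a covariant module in $P'$. In each variable, it satisfies (b) by Lemma \ref{cont} and \eqref{kill}.

\emph{Step 1. For a plane $a$ of positive slope, $N(a,L')$ is almost acyclic.} Consider the module $N(a,-)$ over $L'<\cA'<L'^+$. Take the slopes in $\cA'$ greater than that of $a$. Then (a) is Lemma \ref{planes}$(ii)$.

\emph{Step 2. The complex $N(L,L')$ is almost acyclic.} Consider the module $N(-,L')$ over $L<\cA<L^+$. Then (a) is Step 1.

\emph{Step 3. If $S^\sharp$ is acyclic, then $\RHom_A(S,\bM_{L'})$ is almost acyclic.} Replace $S$ by a semi-free resolution, and consider the module $P\mapsto\hom_A(S,\bM_P)$ over $L'<\cA'<L'^+$. Then (a) is Lemma \ref{planes}$(i)$, and (b) follows from \eqref{kill}.

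\emph{Step 4.} By Lemma \ref{same}, we have $\bM_{L'}^\sharp=\Four(L')$. Let $S$ be the cone of the adjunction map
$$\bM_{L'}\to\mathbf R\rho\Four(L').$$
By Proposition \ref{serre}, $S^\sharp$ is acyclic. So $\RHom_A(S,\mathbf R\rho\Four(L'))=0$ by adjunction, while $\RHom_A(S,\bM_{L'})$ is almost acyclic by Step 3. Hence $\RHom_A(S,S)$ is almost acyclic. In particular, $T^\nu\cdot\mathrm{id}_S=0$ for every $\nu>0$, and so $\RHom_A(M_L,S)$ is almost acyclic.

The map in the theorem is induced by the composition
\begin{multline*}
CF(L,L')\to\RHom_A(M_L,\bM_{L'})\to\RHom_A(M_L,\mathbf R\rho\Four(L'))\\
=\RHom_{X\dl}(\Four(L),\Four(L')).
\end{multline*}
The first arrow has an almost acyclic cone by Step 2, and we have just shown the same for the second. \qed

\end{document}
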